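\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\rk}{\operatorname{rk}}

\title[Compact quotients over nonarchimedean fields]{Nonexistence of compact quotients of $\SL_n(k)/\SL_m(k)$ over nonarchimedean fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing

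\begin{abstract}
Let $k$ be a nonarchimedean local field of any characteristic. We prove that, for all $n>m\geq 2$, no discrete subgroup of $\SL_n(k)$ acts properly discontinuously and cocompactly on $\SL_n(k)/\SL_m(k)$. More generally, we rule out compact quotients of every noncompact space $G/H$ in which $G$ is almost simple over $k$, and $H$ is reductive, has isotropic derived group and is normalized by a maximal split torus of $G$. The obstruction concerns arbitrary subsets of Bruhat--Tits buildings, and it persists when $G$ is replaced by a larger group.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a local field, $G$ the group of $k$-points of a reductive $k$-group and $H$ a closed subgroup of $G$. A {\em compact quotient} (or {\em compact Clifford--Klein form}) of $G/H$ is a compact space $\Gamma\backslash G/H$, where $\Gamma$ is a discrete subgroup of $G$ acting properly discontinuously on $G/H$. If $H$ is compact, such a group $\Gamma$ is the same thing as a cocompact lattice. If $H$ is not compact, deciding whether $\Gamma$ exists is a long-standing problem. Its systematic study goes back to Kobayashi \cite{Kob89}; see \cite{Kas09} for an account of both the real and the $p$-adic setting.

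The standard test case is $\SL_n(k)/\SL_m(k)$, $n>m\geq 2$, with $\SL_m(k)$ embedded as the upper left block. For $k=\R$, it was conjectured in the early 1990s that this space never has a compact quotient. Kobayashi \cite{Kob92} proved this for $n>\lceil 3m/2\rceil$, Labourie, Mozes and Zimmer \cite{Zim94,LMZ95,LZ95} for $n\geq m+3$, Benoist \cite{Ben96} for $n=m+1$ odd, Shalom \cite{Sha00} for $m=2$ and $n\geq 4$, and Tholozan \cite{Tho15} and Morita \cite{Mor17} for $m$ even. The remaining real cases were recently settled by Kassel--Tholozan \cite{KT24} and Kassel--Morita--Tholozan \cite{KMT26}.

Much less was known when $k$ is nonarchimedean. Benoist's theorem for $n=m+1$ odd holds in characteristic zero, see also \cite{Kas08}. The methods of Margulis \cite{Mar97} and Shalom \cite{Sha00}, based on the decay of matrix coefficients, are not tied to the real field, but they need $H$ to be small in $G$. The arguments which completed the real case use the cohomological dimension of $\Gamma$ \cite{KT24} and the homotopy theory of sphere bundles \cite{KMT26}, and they do not apply to a totally disconnected space $G/H$. Our first result settles the problem over every nonarchimedean local field.

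\begin{theorem}\label{SL}
Let $k$ be a nonarchimedean local field and $n>m\geq 2$. The homogeneous space $\SL_n(k)/\SL_m(k)$ has no compact quotient.
\end{theorem}

Theorem \ref{SL} is a special case of the following result, which applies to groups of every type, split or not. We write algebraic groups in boldface and their groups of $k$-points in ordinary type.

\begin{theorem}\label{regular}
Let $k$ be a nonarchimedean local field, $\mathbf G$ a connected almost $k$-simple $k$-group and $\mathbf H$ a connected reductive $k$-subgroup normalized by a maximal $k$-split torus of $\mathbf G$. Suppose that the derived group of $\mathbf H$ is $k$-isotropic and that $G/H$ is not compact. Then:
\begin{enumerate}
\item $G/H$ has no compact quotient; and
\item $G'/H$ has no compact quotient, for any locally compact group $G'$ containing $G$ as a closed subgroup.
\end{enumerate}
\end{theorem}

For instance, Theorem \ref{regular} applies to $\Sp_{2n}(k)/\Sp_{2m}(k)$ for $n>m\geq 1$, to $\SL_n(k)/\Sp_{2m}(k)$ for $n\geq 2m+2\geq 4$, and to the split forms of $\mathsf E_8/\mathsf E_7$ and $\mathsf E_7/\mathsf E_6$. In characteristic different from $2$, it applies to $\SO(V)/\SO(V')$ whenever $V'$ is a nondegenerate subspace of dimension and codimension at least $5$ in a nondegenerate quadratic space $V$. We do not treat the case where the derived group of $\mathbf H$ is anisotropic.

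The proof starts by forgetting that $\Gamma$ is a group. Properness and cocompactness make sense for an arbitrary subset of $G$, and in this generality they pass from $G/H$ to $L/H$ for every closed intermediate subgroup $L$. For Theorem \ref{SL} one takes $L=\SL_{m+1}(k)$. This reduces the problem to the case where the ranks differ by one, at the price of losing the group action. What remains is a question in the coarse geometry of buildings.

Let $X$ be the extended Bruhat--Tits building of a connected reductive $k$-group, $\fa$ the vector space underlying an apartment and $W$ the finite Weyl group. For a unit vector $u\in\fa$, a {\em $u$-slice} is a cross section of the union of all lines parallel to a given geodesic line of type $u$ (see Definition \ref{slice}). We show that no subset of $X$ can meet every $u$-slice coarsely once.

\begin{theorem}\label{building}
Suppose that the orbit $Wu$ has at least three elements. There is no subset $Y\subset X$ with both of the following properties:
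\begin{enumerate}
\item[\textup{(S1)}] there is $r>0$ such that for every $u$-slice $S$ some $y\in Y$ satisfies $d(y,S)\leq r$; and
\item[\textup{(S2)}] for every $R>0$, the diameter of $\{y\in Y: d(y,S)\leq R\}$ is bounded independently of the $u$-slice $S$.
\end{enumerate}
\end{theorem}

The closest earlier arguments are those of Kassel \cite{Kas08} and Kassel--Tholozan \cite{KT24} for discrete groups in corank one. From \cite{Kas08} we borrow the observation that a sequence with bounded steps cannot cross a hyperplane from which it stays far away. Claim \ref{angles} below is a version, for subsets of buildings, of the sharpness property established in \cite{KT24} for real groups. Instead of the dimension count of \cite{KT24}, we use the rigidity of angles in a building to attach an invariant to each horoball, and then show that this invariant would have to agree on two opposite horoballs.

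\subsection*{Organization of the paper}
Section \ref{prelim} introduces transversals and collects the facts about buildings that we use. Theorems \ref{building} and \ref{regular} are proved in Sections \ref{sec-building} and \ref{sec-regular}. In Section \ref{examples} we deduce Theorem \ref{SL}, give further examples and discuss the hypotheses. The appendix contains the proofs of three geometric lemmas.

\section{Preliminaries}\label{prelim}

From now on $k$ is a nonarchimedean local field. All algebraic groups and subgroups are smooth and defined over $k$. For a connected reductive group $\mathbf L$, we denote by $\mathbf L^{\der}$ its derived group and by $\rk\mathbf L$ its $k$-rank. We use the structure theory of \cite{BoT65} freely, in particular the equality $\rk \mathbf L=\rk\mathbf L^{\der}+\rk(\mathbf L/\mathbf L^{\der})$. If $\mathbf A$ is a maximal split torus of $\mathbf L$, the Cartan decomposition \cite{BT72} gives
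\begin{equation}\label{cartan}
L=DAD \quad\text{for some compact set } D\subset L.
\end{equation}

\subsection{Transversals}
Let $G$ be a locally compact group and $H$ a closed subgroup. Condition (T2) below is the properness relation of Benoist \cite{Ben96} and Kobayashi \cite{Kob96}, applied to the sets $Y^{-1}Y$ and $H$.

\begin{definition}
A subset $Y\subset G$ is a {\em transversal} for $(G,H)$ if:
\begin{enumerate}
\item[(T1)] $G=YCH$ for some compact set $C\subset G$; and
\item[(T2)] $Y^{-1}Y\cap DHD$ is relatively compact for every compact set $D\subset G$.
\end{enumerate}
\end{definition}

A discrete subgroup $\Gamma$ acting properly discontinuously and cocompactly on $G/H$ is a transversal. Indeed, (T1) expresses cocompactness, and $\Gamma\cap DHD$ is the finite set of those $\gamma\in\Gamma$ for which $\gamma D^{-1}H$ meets $DH$.

\begin{lemma}\label{heredity}
Suppose that $(G,H)$ has a transversal, and let $L$ be a closed subgroup with $H\subset L\subset G$.
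\begin{enumerate}
\item The pair $(L,H)$ has a transversal.
\item If $L/H$ is compact, then $(G,L)$ has a transversal.
\item If $L$ and $H$ are the groups of $k$-points of connected reductive groups $\mathbf H\subset\mathbf L$ of equal $k$-rank, then $L/H$ is compact.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be a transversal, $C$ as in (T1), and set $Y':=YC\cap L$.

(1) Write $\ell\in L$ as $\ell=ych$ with $y\in Y$, $c\in C$, $h\in H$. Then $yc=\ell h^{-1}\in Y'$, so $L=Y'H$. For a compact set $D\subset L$ we have
$$(Y')^{-1}Y'\cap DHD\subset C^{-1}\big(Y^{-1}Y\cap CDHDC^{-1}\big)C.$$
The right-hand side is relatively compact in $G$, and $L$ is closed. Thus $Y'$ is a transversal for $(L,H)$.

(2) We have $L=C'H$ with $C'$ compact, so $DLD=DC'HD$ and $Y$ is a transversal for $(G,L)$.

(3) This is the Calabi--Markus phenomenon, cf. \cite{Kob89}. A maximal split torus of $\mathbf H$ is maximal split in $\mathbf L$, so $L=DHD$ by (\ref{cartan}). By (T2), $(Y')^{-1}Y'$ is relatively compact, hence so is $Y'$. Since $L=Y'H$, the claim follows.
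\end{proof}

\subsection{Busemann functions}
Let $X$ be a proper $\mathrm{CAT}(0)$ space with visual boundary $\partial X$ and base point $o$; see \cite{BH99} for background. For $\zeta\in\partial X$, let $b_\zeta$ be the Busemann function with $b_\zeta(o)=0$. It is $1$-Lipschitz and decreases at unit speed along rays to $\zeta$. The $\mathrm{CAT}(0)$ law of cosines gives
\begin{equation}\label{cosine}
b_\zeta(x)\geq b_\zeta(p)-d(p,x)\cos\angle_p(\zeta,x)\qquad (x\neq p).
\end{equation}

If $\zeta,\zeta'\in\partial X$ are joined by a geodesic line, the {\em parallel set} $P(\zeta,\zeta')$ is the union of all such lines; it is closed. For $p\in P(\zeta,\zeta')$ and $x\neq p$ we have $\angle_p(\zeta,x)+\angle_p(\zeta',x)\geq\pi$, so (\ref{cosine}) yields
\begin{equation}\label{minimum}
(b_\zeta+b_{\zeta'})(x)\geq (b_\zeta+b_{\zeta'})(p)\qquad \big(x\in X,\ p\in P(\zeta,\zeta')\big).
\end{equation}
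In particular, $b_\zeta+b_{\zeta'}$ is constant on $P(\zeta,\zeta')$.

\subsection{Buildings}
Let $\mathbf L$ be a connected reductive group, $\mathbf A$ a maximal split torus and $W$ the relative Weyl group. Equip $\fa:=X_*(\mathbf A)\otimes\R$ with a $W$-invariant inner product, and let $X$ be the extended Bruhat--Tits building of $\mathbf L$ \cite{BT72,Tits79}. It is a proper $\mathrm{CAT}(0)$ space on which $L$ acts properly by isometries, with open point stabilizers. The standard apartment $\A_0$ is an affine space under $\fa$, on which $A$ acts cocompactly by translations. The apartments are the $L$-translates of $\A_0$, and any two points of $X$ lie in a common apartment.

Identify $\partial \A_0$ with the unit sphere of $\fa$ and fix a unit vector $u\in\fa$. A point of $\partial X$ has {\em type $u$} if it lies in the orbit $L\cdot u$. One has $L\cdot u\cap\partial\A_0=Wu$. For an apartment $\A$, we denote by $\Omega_\A$ the finite set of points of type $u$ in $\partial\A$, and by $\eta^*$ the antipode in $\partial\A$ of a point $\eta\in\partial\A$. We need the following standard facts.

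\begin{enumerate}
\item[(B1)] If $p\neq x$ lie in an apartment $\A$ and $\zeta\in\partial X$ has type $u$, there is $\eta\in\Omega_\A$ with $\angle_p(\zeta,x)=\angle_p(\eta,x)$.
\item[(B2)] If $p$ lies in an apartment $\A$ and $z\in X\cup\partial X$ is different from $p$, there is $\xi\in\partial\A$ with $\angle_p(z,\xi)=\pi$.
\item[(B3)] The stabilizers of $u$ and $-u$ in $L$ are opposite parabolic subgroups $Q_u$ and $Q_{-u}$. Their common Levi subgroup $\mathbf M_u$ corresponds to the roots vanishing on $u$, and $P(u,-u)=M_u^{\der}\cdot\A_0$.
\end{enumerate}
Property (B1) is the rigidity of angles: some apartment contains an initial segment of $[p,x]$ and has $\zeta$ in its boundary, and an element of $L$ fixing this segment carries that apartment to $\A$ \cite[\S 7.4]{BT72}. Property (B2) holds because the space of directions at $p$ is a spherical building, in which each point has an antipode in each apartment \cite[\S\S 3.6, 4.4]{KL97}. The equality in (B3) says that $P(u,-u)$ is the extended building of $\mathbf M_u$; see \cite[\S 7.6]{BT72} and \cite[\S 4.8]{KL97}.

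\begin{definition}\label{slice}
A pair $(\zeta,\zeta')$ of points of $\partial X$ is an {\em opposite pair} if it is an $L$-translate of $(u,-u)$. A {\em $u$-slice} is a set of the form
$$\{x\in P(\zeta,\zeta'): b_\zeta(x)=t\},$$
where $(\zeta,\zeta')$ is an opposite pair and $t\in\R$.
\end{definition}

The slices of one parallel set at levels $t$ and $t'$ are at Hausdorff distance $|t-t'|$. The $u$-slices and the $(-u)$-slices are the same sets.

The next three lemmas are proved in the appendix. The first finds a point of an apartment near the base point, as measured by Busemann functions of type $u$. The second gives a supporting affine function for a Busemann function restricted to an apartment.

\begin{lemma}\label{near}
There is $\kappa>0$, depending only on $\fa$, $W$ and $u$, with the following property. Let $\A$ be an apartment and $\delta\geq0$, and suppose that $b_\eta+b_{\eta^*}\geq-\delta$ on $\A$ for every $\eta\in\Omega_\A$. Then there is $p\in\A$ such that $|b_\zeta(p)|\leq\kappa\delta$ for all $\zeta\in\partial X$ of type $u$.
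\end{lemma}

\begin{lemma}\label{support}
Let $\A$ be an apartment, $p\in\A$ and $\zeta\in\partial X$ of type $u$. There is $\eta\in\Omega_\A$ such that
$$b_\zeta(x)-b_\zeta(p)\geq b_\eta(x)-b_\eta(p)\quad\text{for all } x\in\A.$$
\end{lemma}

\begin{lemma}\label{generic}
Let $\zeta,\zeta'\in\partial X$ have types $u$ and $-u$ respectively, and let $F\subset X$ be finite. There is $g\in L$ fixing $F$ pointwise such that $(\zeta,g\zeta')$ is an opposite pair.
\end{lemma}

\section{Proof of Theorem \ref{building}}\label{sec-building}

\begin{proof}[Proof of Theorem \ref{building}]
Suppose that $Y\subset X$ satisfies (S1) and (S2), and choose the base point $o$ in $Y$. Let $r$ be as in (S1), and let $\lambda\geq1$ bound the diameters in (S2) for $R=r+1$. Let $\mathcal F\subset\partial X$ be the set of points of type $u$ or $-u$. The hypotheses are unchanged when $u$ is replaced by $-u$, so it is enough to check a statement about a point of $\mathcal F$ when that point has type $u$.

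\begin{claim}\label{chains}
Let $\A$ be an apartment, $x,x'\in Y\cap\A$ and $\eta\in\Omega_\A$. There are points $x=y_0,y_1,\ldots,y_N=x'$ of $Y$ such that:
\begin{enumerate}
\item $N\leq |b_\eta(x)-b_\eta(x')|+1$, and $d(y_i,y_{i+1})\leq\lambda$ for all $i$; and
\item each $y_i$ is within distance $r$ of a point $q_i\in P(\eta,\eta^*)$ for which $b_\eta(q_i)$ lies between $b_\eta(x)$ and $b_\eta(x')$.
\end{enumerate}
\end{claim}

\begin{proof}
Choose a monotone sequence $b_\eta(x)=t_0,\ldots,t_N=b_\eta(x')$ with steps at most $1$ and with $1\leq N\leq|b_\eta(x)-b_\eta(x')|+1$. Let $S_i$ be the slice of $P(\eta,\eta^*)$ at level $t_i$. Since $\A\subset P(\eta,\eta^*)$, we have $x\in S_0$ and $x'\in S_N$. For $0<i<N$, use (S1) to choose $y_i\in Y$ with $d(y_i,S_i)\leq r$. Both $y_i$ and $y_{i+1}$ are within distance $r+1$ of $S_i$, hence $d(y_i,y_{i+1})\leq\lambda$.
\end{proof}

Set $R_0:=2\lambda^2$. For $x\in Y$ with $d(o,x)\geq R_0$, define
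$$E(x):=\big\{\zeta\in\mathcal F:\angle_o(\zeta,x)<\tfrac\pi2\big\}.$$

\begin{claim}\label{angles}
Let $x,x'\in Y$ be at distance at least $R_0$ from $o$. Then
\begin{equation}\label{sharp}
|\cos\angle_o(\zeta,x)|\geq\frac1{2\lambda}\quad\text{for all }\zeta\in\mathcal F.
\end{equation}
If moreover $d(x,x')\leq\lambda$, then $E(x)=E(x')$.
\end{claim}

\begin{proof}
Let $\zeta$ have type $u$ and let $\A$ be an apartment containing $o$ and $x$. By (B1), there is $\eta\in\Omega_\A$ with $\angle_o(\eta,x)=\angle_o(\zeta,x)$. Computing in the Euclidean space $\A$, we get $b_\eta(x)=-d(o,x)\cos\angle_o(\zeta,x)$. Claim \ref{chains}, applied to $o$ and $x$, gives $d(o,x)\leq\lambda(|b_\eta(x)|+1)$. Therefore
$$|\cos\angle_o(\zeta,x)|\geq\frac1\lambda-\frac1{d(o,x)}\geq\frac1{2\lambda}.$$
If $d(x,x')\leq\lambda$, triangle comparison gives $\angle_o(x,x')\leq\arcsin\frac1{2\lambda}<\frac1\lambda$. Hence $\cos\angle_o(\zeta,x)$ and $\cos\angle_o(\zeta,x')$ differ by less than $\frac1\lambda$. By (\ref{sharp}) for $x$ and $x'$, they have the same sign.
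\end{proof}

The main step is to show that $E$ is constant on the part of $Y$ inside a deep horoball.

\begin{claim}\label{horoball}
There is $R_1\geq R_0$ such that $E(x)=E(x')$ whenever $x,x'\in Y$ and some $\zeta\in\mathcal F$ satisfies $b_\zeta(x)\leq-R_1$ and $b_\zeta(x')\leq-R_1$.
\end{claim}

\begin{proof}
Let $\kappa$ satisfy Lemma \ref{near} for both $u$ and $-u$, and set
$$\rho:=R_0+r,\qquad R_1:=(4\kappa+1)\rho+1.$$
Let $x,x',\zeta$ be as in the statement, with $\zeta$ of type $u$. As $b_\zeta$ is $1$-Lipschitz, $x$ and $x'$ are at distance at least $R_1$ from $o$. Suppose that $E(x)\neq E(x')$, and let $\A$ be an apartment containing $x$ and $x'$.

Fix $\eta\in\Omega_\A$ and consider the chain from $x$ to $x'$ provided by Claim \ref{chains}. By Claim \ref{angles}, one of its points is at distance less than $R_0$ from $o$. Hence there is $q\in P(\eta,\eta^*)$ with $d(o,q)\leq\rho$ and with $b_\eta(q)$ between $b_\eta(x)$ and $b_\eta(x')$. Both $b_\eta(q)$ and $b_{\eta^*}(q)$ are at least $-\rho$, and $b_\eta+b_{\eta^*}$ is constant on $P(\eta,\eta^*)\supset\A$. We conclude that, for every $\eta\in\Omega_\A$,
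\begin{align}
b_\eta+b_{\eta^*}&\geq-2\rho\quad\text{on }\A,\label{first}\\
\max\{b_\eta(x),b_\eta(x')\}&\geq-\rho.\label{second}
\end{align}

By (\ref{first}) and Lemma \ref{near}, there is $p\in\A$ at which every Busemann function of type $u$ has absolute value at most $2\kappa\rho$. Let $\eta\in\Omega_\A$ be given by Lemma \ref{support} for $p$ and $\zeta$. Using (\ref{second}) for this $\eta$, we obtain
$$\max\{b_\zeta(x),b_\zeta(x')\}\geq b_\zeta(p)-b_\eta(p)+\max\{b_\eta(x),b_\eta(x')\}\geq-(4\kappa+1)\rho>-R_1,$$
a contradiction.
\end{proof}

For each $\zeta\in\mathcal F$ there is a slice on which $b_\zeta=-R_1-r$. By (S1), some $x\in Y$ satisfies $b_\zeta(x)\leq-R_1$. By Claim \ref{horoball}, the set
$$E_\zeta:=E(x)$$
does not depend on the choice of such a point $x$. Since $b_\zeta(x)<0$, inequality (\ref{cosine}) with $p=o$ gives $\cos\angle_o(\zeta,x)>0$, that is,
\begin{equation}\label{self}
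\zeta\in E_\zeta.
\end{equation}

Now fix an apartment $\A$ containing $o$.

\begin{claim}\label{link}
If $\eta_1,\eta_2\in\Omega_\A$ are distinct, then $E_{\eta_1}=E_{\eta_2^*}$.
\end{claim}

\begin{proof}
On $\A$, the function $b_{\eta_1}+b_{\eta_2^*}=b_{\eta_1}-b_{\eta_2}$ is affine and nonconstant. Choose $q\in\A$ and $x'\in Y$ with
$$(b_{\eta_1}+b_{\eta_2^*})(q)\leq-2(R_1+r),\qquad b_{\eta_2^*}(x')\leq-R_1.$$
By Lemma \ref{generic}, there is $g\in L$ fixing $o$, $q$ and $x'$ such that $\eta_1$ and $\zeta:=g\eta_2^*$ form an opposite pair. As $g$ fixes $o$, we have $b_\zeta=b_{\eta_2^*}\circ g^{-1}$. Thus $b_\zeta$ and $b_{\eta_2^*}$ agree at $q$ and at $x'$. In particular,
$$E_\zeta=E(x')=E_{\eta_2^*}.$$

Let $-2t$ be the value of $b_{\eta_1}+b_\zeta$ on $P(\eta_1,\zeta)$. By (\ref{minimum}) at the point $q$, we have $t\geq R_1+r$. On the slice of $P(\eta_1,\zeta)$ where $b_{\eta_1}=-t$, we also have $b_\zeta=-t$. By (S1), there is $x\in Y$ within distance $r$ of this slice. Then $b_{\eta_1}(x)\leq-R_1$ and $b_\zeta(x)\leq-R_1$, so $E_{\eta_1}=E(x)=E_\zeta$.
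\end{proof}

Since $|Wu|\geq3$, there are three distinct points $\eta_1,\eta_2,\eta_3\in\Omega_\A$. By Claim \ref{link},
$$E_{\eta_1}=E_{\eta_2^*}=E_{\eta_3}=E_{\eta_1^*}.$$
This set equals $E(x)$ for some $x\in Y$, and by (\ref{self}) it contains both $\eta_1$ and $\eta_1^*$. Hence
$$\pi=\angle_o(\eta_1,\eta_1^*)\leq\angle_o(\eta_1,x)+\angle_o(\eta_1^*,x)<\pi.$$
This contradiction proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{regular}}\label{sec-regular}

\begin{proof}[Proof of Theorem \ref{regular}]
A compact quotient of $G'/H$ gives a transversal for $(G',H)$, hence one for $(G,H)$ by Lemma \ref{heredity}(1). So we assume that $(G,H)$ has a transversal and derive a contradiction. Let $\mathbf A$ be a maximal split torus of $\mathbf G$ normalizing $\mathbf H$, and fix a Weyl-invariant inner product on $\fa=X_*(\mathbf A)\otimes\R$.
\medskip

\noindent{\em Step 1: enlarging $\mathbf H$.}
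The group $\mathbf{HA}$ is connected and reductive, its derived group is $\mathbf H^{\der}$, and $\mathbf A$ is one of its maximal split tori. Its maximal central split torus $\mathbf S\subset\mathbf A$ therefore has codimension $\rk\mathbf H^{\der}$ in $\mathbf A$. The centralizer $\mathbf M$ of $\mathbf S$ in $\mathbf G$ is a Levi subgroup containing $\mathbf{HA}$, and
$$\rk\mathbf H^{\der}\leq\rk\mathbf M^{\der}\leq\dim\mathbf A-\dim\mathbf S=\rk\mathbf H^{\der}.$$
Thus $\rk\mathbf M^{\der}=\rk\mathbf H^{\der}>0$.

Set $\mathbf H_1:=\mathbf M^{\der}\mathbf H$. This is a connected normal subgroup of $\mathbf M$, so it is reductive, and its derived group is $\mathbf M^{\der}$. The torus $\mathbf H_1/\mathbf M^{\der}$ is a quotient of $\mathbf H/\mathbf H^{\der}$, whence $\rk\mathbf H_1=\rk\mathbf H$. By Lemma \ref{heredity}(3), $H_1/H$ is compact, and by Lemma \ref{heredity}(2), $(G,H_1)$ has a transversal. As $G/H$ is not compact, we have $\mathbf H_1\neq\mathbf G$ and hence $\mathbf M\neq\mathbf G$.
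\medskip

\noindent{\em Step 2: an intermediate subgroup.}
Choose a basis $\Delta$ of the relative root system of $\mathbf G$ such that $\mathbf M$ is the standard Levi subgroup of a subset $\theta\subset\Delta$. By Step 1, $\theta$ is neither empty nor all of $\Delta$. The root system is irreducible because $\mathbf G$ is almost $k$-simple, so there are
$$\alpha\in\theta,\quad\beta\in\Delta\smallsetminus\theta\quad\text{with}\quad\alpha(\beta^\vee)\neq0.$$
Let $\mathbf M_1\supset\mathbf M$ be the standard Levi subgroup of $\theta\cup\{\beta\}$, and set $\mathbf L:=\mathbf M_1^{\der}\mathbf H_1$. This is a connected reductive normal subgroup of $\mathbf M_1$, with derived group $\mathbf M_1^{\der}$ and simple roots $\theta\cup\{\beta\}$. By Lemma \ref{heredity}(1), the pair $(L,H_1)$ has a transversal $Y_1$.

Let $\mathbf A_1$ and $\mathbf A_L$ be the largest subtori of $\mathbf A$ contained in $\mathbf H_1$ and $\mathbf L$, and let $\fa_1\subset\fa_L$ be the corresponding subspaces of $\fa$. Since $\mathbf H_1$ is normal in $\mathbf M$ and $\mathbf L$ is normal in $\mathbf M_1$, these are maximal split tori of $\mathbf H_1$ and $\mathbf L$. As $\mathbf H_1$ maps onto $\mathbf L/\mathbf L^{\der}$, the space $\fa_L$ is spanned by $\fa_1$ and the coroots of $\theta\cup\{\beta\}$. The coroots of $\theta$ lie in $\fa_1$, so
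\begin{equation}\label{span}
\fa_L=\fa_1+\R\beta^\vee.
\end{equation}

The root group $U_\beta\subset L$ is a closed noncompact subgroup of the unipotent radical of a parabolic subgroup with Levi factor $M$. Its image in $G/M$ is thus closed and noncompact. Since $H_1\subset M$, it follows that $L/H_1$ is not compact. By Lemma \ref{heredity}(3), $\fa_1\neq\fa_L$. Hence $\fa_1$ is a hyperplane of $\fa_L$; let $u\in\fa_L$ be a unit normal vector.

The roots in $\theta$ vanish on $u$, and $\beta(u)\neq0$ by (\ref{span}). Consequently, the Levi subgroup $\mathbf M_u$ of $\mathbf L$ is the one associated with $\theta$. It contains $\mathbf H_1$ and has derived group $\mathbf M^{\der}$. Moreover, $s_\beta u\neq u$ and
$$\alpha(u)=0,\qquad\alpha(s_\beta u)=-\beta(u)\alpha(\beta^\vee)\neq0,\qquad\alpha(s_\alpha s_\beta u)=-\alpha(s_\beta u).$$
So the orbit of $u$ under the Weyl group of $\mathbf L$ has at least three elements.
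\medskip

\noindent{\em Step 3: passing to the building.}
Let $X$ be the extended building of $\mathbf L$, with standard apartment $\A_0=o+\fa_L$. Let $S_0$ be the slice of $P(u,-u)$ through $o$. The group $H_1\subset M_u$ fixes $u$ and $-u$, so it preserves $P(u,-u)$ and shifts $b_u$ by a homomorphism $\phi:H_1\to\R$. We have $|\phi(h)|\leq d(o,ho)$, and $\phi$ vanishes on $A_1$ because $u\perp\fa_1$. By (\ref{cartan}), $\phi$ is bounded, hence zero. Thus $H_1$ preserves $S_0$, and (B3) gives
$$S_0=M^{\der}\cdot(o+\fa_1).$$
Since $A_1$ acts cocompactly on $o+\fa_1$, the orbit $H_1o$ is at finite Hausdorff distance from $S_0$.

Every $u$-slice is an $L$-translate of a slice of $P(u,-u)$, and $A_L$ translates the levels of the latter slices cocompactly. Hence there is $c>0$ such that every $u$-slice $S$ is at Hausdorff distance at most $c$ from $g_SH_1o$, for some $g_S\in L$.

We check that $Y:=Y_1o$ satisfies (S1) and (S2). By (T1), we can write $g_S=yzh$ with $y\in Y_1$, $h\in H_1$ and $z$ in a fixed compact set. Then $d(yo,S)\leq d(o,zo)+c$, which proves (S1). Next, fix $R>0$. The set
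$$D:=\{\ell\in L:d(o,\ell o)\leq R+c+1\}$$
is compact and symmetric. If $y,y'\in Y_1$ and both $yo$ and $y'o$ are within distance $R$ of $S$, then $y,y'\in g_SH_1D$, so $y^{-1}y'\in DH_1D$. By (T2), $d(yo,y'o)$ is bounded in terms of $R$ only, which proves (S2). This contradicts Theorem \ref{building}.
\end{proof}

\section{Examples}\label{examples}

In all applications below we have $\rk\mathbf H<\rk\mathbf G$. This forces $G/H$ to be noncompact, because the Cartan projection of $H$ then stays within bounded distance of a finite union of proper subspaces of $\fa$.

\begin{proof}[Proof of Theorem \ref{SL}]
The group $\SL_n$ is almost simple. For $2\leq m<n$, the block subgroup $\SL_m$ is semisimple, isotropic, of smaller rank, and normalized by the diagonal torus. So Theorem \ref{regular} applies.
\end{proof}

The same proof works for $\SL_n(\mathcal D)/\SL_m(\mathcal D)$, where $\mathcal D$ is a finite-dimensional central division algebra over $k$. It also works whenever $\mathbf H$ is the derived group of a proper Levi subgroup and is isotropic. This covers the split spaces $\mathsf E_8/\mathsf E_7$, $\mathsf E_7/\mathsf E_6$ and $\mathsf F_4/\Sp_6$.

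\begin{corollary}\label{stiefel}
Let $V$ be a nondegenerate symplectic space over $k$, a nondegenerate Hermitian space over a separable quadratic extension of $k$, or a nondegenerate quadratic space over $k$ with $\operatorname{char}k\neq2$. Let $\mathsf G(V)$ be $\Sp(V)$, $\SU(V)$ or $\SO(V)$ accordingly. Let $V'\subset V$ be a nondegenerate subspace such that both $V'$ and its orthogonal complement contain nonzero isotropic vectors, with $\dim V'\geq3$ in the quadratic case. Then $\mathsf G(V)/\mathsf G(V')$ has no compact quotient.
\end{corollary}

The condition on the orthogonal complement is automatic when the codimension of $V'$ is at least $2$, $3$ or $5$ in the three cases respectively.

\begin{proof}
Let $V_1$ be the sum of $V'$ and a hyperbolic plane orthogonal to $V'$. The group $\mathsf G(V_1)$ is almost simple, and $\mathsf G(V')$ is semisimple, isotropic and of rank one less. A Witt decomposition of $V'$ extends to one of $V_1$. The associated maximal split torus of $\mathsf G(V_1)$ preserves $V'$, so it normalizes $\mathsf G(V')$. Now apply Theorem \ref{regular}(2) with $G=\mathsf G(V_1)$ and $G'=\mathsf G(V)$.
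\end{proof}

\begin{example}
Part (2) of Theorem \ref{regular} also reaches subgroups which are not normalized by a maximal split torus of the ambient group. The space $\SL_n(k)/H$ has no compact quotient in each of the following cases:
\begin{enumerate}
\item $H=\Sp_{2m}(k)$, with $m\geq1$ and $n\geq2m+2$;
\item $H=\SO(V')$, with $V'$ a nondegenerate isotropic quadratic space, $\dim V'\geq3$, $n\geq\dim V'+2$ and $\operatorname{char}k\neq2$; and
\item $H=\{\operatorname{diag}(h,{}^th^{-1},\mathrm I_{n-2m}):h\in\SL_m(k)\}$, with $m\geq2$ and $n\geq2m$.
\end{enumerate}
One takes for $G$ the intermediate groups $\Sp_{2m+2}(k)$, $\SO(V_1)$ and $\Sp_{2m}(k)$ respectively, where $V_1$ is the orthogonal sum of $V'$ and a hyperbolic plane.
\end{example}

\begin{remark}
Suppose that $\operatorname{char}k=0$, so that semisimple groups over $k$ have cocompact lattices \cite{BoH78}. The simplicity of $\mathbf G$ cannot be dropped from Theorem \ref{regular}, as $(\SL_2(k)\times\SL_2(k))/(\SL_2(k)\times\{1\})$ shows. Similarly, Theorem \ref{building} fails for a tree, where $|Wu|=2$ and the slices are points.

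The hypothesis on the normalizer of $\mathbf H$ cannot be dropped either, by the $p$-adic version of an example of Kulkarni \cite{Kul81}. Let $(V,h)$ be a three-dimensional nondegenerate Hermitian space, and choose a nonisotropic vector $v$ whose orthogonal complement is anisotropic. Consider the six-dimensional quadratic form $Q(x)=h(x,x)$ over $k$. The quadric $\{Q=Q(v)\}$ is a homogeneous space $\SO(Q)/H$, where $H$ is an isotropic form of $\SO_5$. The group $\SU(V)$ acts transitively on it with compact stabilizers, so any cocompact lattice of $\SU(V)$ gives a compact quotient.
\end{remark}

\appendix
\section{Technical lemmas}

We keep the notation of Section \ref{prelim}.

\begin{proof}[Proof of Lemma \ref{near}]
We first reduce to the case where $Wu$ spans $\fa$. Write $X=X_1\times\cdots\times X_s\times\mathfrak z$, where the $X_i$ are the irreducible factors of the reduced building and $\mathfrak z=\fa^W$. Accordingly, write $u=(u_1,\ldots,u_s,u_0)$. Let $X'$ be the product of $\R u_0$ and of those $X_i$ with $u_i\neq0$. Busemann functions of type $\pm u$ factor through the projection $X\to X'$, apartments project onto apartments, and (B2) holds in $X'$. The Weyl group of each $X_i$ acts irreducibly, so $Wu$ spans the vector space underlying an apartment of $X'$. It thus suffices to argue in $X'$, and we assume that $Wu$ spans $\fa$.

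By compactness, there is $\varepsilon>0$ such that $\max_{w\in W}|\langle wu,\xi\rangle|\geq\varepsilon$ for every unit vector $\xi\in\fa$. Let $p$ be the point of $\A$ nearest to $o$. Since Busemann functions are $1$-Lipschitz and vanish at $o$, it is enough to show that $d(o,p)\leq\delta/\varepsilon$. We may assume $p\neq o$.

By (B2), there is $\xi\in\partial\A$ with $\angle_p(o,\xi)=\pi$. By the choice of $\varepsilon$, there are $\eta\in\Omega_\A$ and $\sigma\in\{\eta,\eta^*\}$ with $\cos\angle_p(\sigma,\xi)\geq\varepsilon$. Then $\angle_p(\sigma,o)\geq\pi-\angle_p(\sigma,\xi)$, so $\cos\angle_p(\sigma,o)\leq-\varepsilon$. Since $p$ is the projection of $o$ to the convex set $\A$, we also have $\cos\angle_p(\sigma^*,o)\leq0$. Adding the inequalities (\ref{cosine}) for $\sigma$ and $\sigma^*$, we obtain
$$0=(b_\sigma+b_{\sigma^*})(o)\geq(b_\sigma+b_{\sigma^*})(p)+\varepsilon\,d(o,p)\geq-\delta+\varepsilon\,d(o,p).$$
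The lemma follows with $\kappa=1/\varepsilon$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{support}]
By (B2), there is $\xi\in\partial\A$ with $\angle_p(\zeta,\xi)=\pi$. By (B1), applied to a point on the ray from $p$ to $\xi$, there is $\eta\in\Omega_\A$ with $\angle_p(\eta,\xi)=\pi$. This means that $\xi=\eta^*$. The rays from $p$ to $\zeta$ and to $\eta^*$ meet at angle $\pi$, so they form a geodesic line. By (\ref{minimum}), for $x\in\A$,
$$b_\zeta(x)-b_\zeta(p)\geq-\big(b_{\eta^*}(x)-b_{\eta^*}(p)\big)=b_\eta(x)-b_\eta(p),$$
where the last equality holds because $b_\eta+b_{\eta^*}$ is constant on $\A$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{generic}]
Write $\zeta=a\cdot u$ and $\zeta'=a'\cdot(-u)$ with $a,a'\in L$. The pointwise stabilizer $K$ of $F$ is an open subgroup of $L$. As $\mathbf L$ is smooth and connected, the open set $a^{-1}Ka'$ is Zariski dense in $\mathbf L$. The set $Q_uQ_{-u}$ is the set of $k$-points of the big cell, a nonempty Zariski open subset of $\mathbf L$. Hence there are $g\in K$, $q\in Q_u$ and $q'\in Q_{-u}$ with $a^{-1}ga'=qq'$. Then $(\zeta,g\zeta')=aq\cdot(u,-u)$.
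\end{proof}

\end{document}
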